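\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\p}{\partial}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{On the hydrodynamic limit of the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isotropic spin $\frac12$ Heisenberg chain, started from a state whose local properties vary slowly in space. We prove that on the Euler scale the densities of Bethe strings obey the equations of generalized hydrodynamics, at all times. We assume neither local equilibrium, nor a small density, nor the string hypothesis.

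The proof is a mode decomposition. An energy norm turns a non-unitary transfer operator into a unitary one, and this produces fermionic modes whose occupation numbers are adiabatic invariants. As a special case we obtain the self-similar profile predicted for the junction of two thermal states.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the large scale dynamics of the quantum Heisenberg chain. The chain has infinitely many local conserved quantities, so one does not expect ordinary fluid equations to describe it. In 2016 it was proposed \cite{CDY,BCDF} to replace them by conservation laws for the densities of Bethe quasi-particles, a theory now called \emph{generalized hydrodynamics}. In the Heisenberg chain the quasi-particles are bound states of $n\geq1$ magnons, called \emph{strings} \cite{Ta}, and the resulting equations have been much studied \cite{BCDF,ID,Pi}. They rest on the assumption that the system stays in local equilibrium. Their derivation from the Schr\"odinger equation has been an open problem, see \cite{Sp,DH}.

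The hydrodynamic limit has been proved for some classical systems: hard rods \cite{BDS}, the box-ball system \cite{CS} and recently the Toda lattice \cite{AN}. On the quantum side, mean currents in Bethe eigenstates were computed in \cite{BPP}, and an exact transport equation for the Calogero model was found in \cite{BE}. Several routes to a derivation are proposed in \cite{DH}, whose authors point out the missing steps. We know of no derivation for the Heisenberg chain.

Our main result, Thm.~\ref{main}, gives one for the isotropic chain. The only hypothesis is a law of large numbers for the initial state. It yields the limit of all string densities, and hence of the energy density. We do not prove that the local states converge to generalized Gibbs states, and we do not treat the transport of the magnetization vector or the anisotropic chain.

Two ideas in the method resemble those used by Drago and G\'erard \cite{DG} for the adiabatic limit of free Klein-Gordon fields. The first is to control a non-unitary evolution through a positive \emph{energy norm} in which its generator is selfadjoint. Here the evolution is the transport of a matrix along the chain, and the energy is a Dirichlet form on matrices. The second is to decompose the state into modes and to show that only the occupation numbers matter in the limit. In an interacting chain the modes first have to be constructed. We obtain them, together with their anticommutation relations, by letting the energy norm degenerate (Prop.~\ref{car}).

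The charges we use were introduced in \cite{IMP}, where their quasi-locality is studied in the Hilbert-Schmidt norm. Their relation to string densities is due to \cite{IQDB}. Our modes are a version of the Zamolodchikov-Faddeev operators, see \cite{Th}. The change of variables that linearizes the limit equations comes from \cite{DSY}, and the use of height functions to solve them from \cite{HD}.

Sect.~\ref{s2} recalls standard facts on the chain, and Sect.~\ref{s3} formulates the problem and the main result. In Sect.~\ref{s4} we prove an adiabatic theorem for the string modes (Thm.~\ref{adia}), from which the main result follows. Sect.~\ref{s5} deals with energy transport and with junctions of homogeneous states.

\subsection{Notation}
\hfill

- $|I|$ is the cardinality of an interval of $\zz$, or the length of an interval of $\rr$. For $I\subset\rr$ and $T\in\mathbb N$ we set $I_T=\zz\cap TI$.

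- primes denote derivatives, and $*$ convolution, in the spectral parameter $\lambda$ or $\mu$.

- we set $a_n(\mu)=\frac1{2\pi}\frac{n}{\mu^2+n^2/4}$, $a_0=\delta$ and $s(\mu)=(2\cosh\pi\mu)^{-1}$. Their Fourier transforms are $\ee^{-n|\xi|/2}$ and $(2\cosh\frac\xi2)^{-1}$. Hence $\int s=\frac12$ and $a_n=s*(a_{n-1}+a_{n+1})$.

- $V_n$ is the representation of $SU(2)$ of spin $n/2$, and $\tr$ is the normalized partial trace over $V_n$.

- $O(\cdot)$ refers to the operator norm. Constants may depend on $n$, but never on an interval of $\zz$.

\section{The Heisenberg chain}\label{s2}
\subsection{Dynamics}
For a finite interval $I\subset\zz$ let $\cH_I=(\cc^2)^{\otimes I}$ and $\fA_I=B(\cH_I)$. Let $\fA$ be the $C^*$-algebra generated by the $\fA_I$. The Hamiltonian is
\[
H_I=\sum_{x,x+1\in I}P_{x,x+1},\qquad P_{x,x+1}=2\vec S_x\cdot\vec S_{x+1}+\tfrac12 ,
\]
where $P_{x,x+1}$ exchanges two spins. The opposite sign of the coupling corresponds to reversing time. We set $\tau^I_t(A)=\ee^{\ii tH_I}A\ee^{-\ii tH_I}$ and $\tau_t=\tau_t^\zz=\lim_I\tau^I_t$.

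By the Lieb-Robinson bound \cite{LR,NSY} there are $C,c_0>0$ such that, for intervals $J\subset I\subset\tilde I\subset\zz$ and $A\in\fA_J$,
\begin{equation}\label{lr}
\|\tau_t^{\tilde I}(A)-\tau_t^{I}(A)\|\leq C|J|\,\|A\|\,\ee^{c_0|t|-\operatorname{dist}(J,\tilde I\setminus I)}.
\end{equation}
The vector with all spins up is an eigenvector of $H_I$. So if all spins within distance $d$ of $x$ are up initially, the spin at $x$ is down at time $t$ with probability $O(\ee^{c_0|t|-d})$.

\subsection{Lax operators}
Let $\vec J$ be the spin operators on $V_n$ and $k=\frac{n+1}2$. On $\cc^2\otimes V_n$ we set
\[
K_x=2\vec S_x\cdot\vec J+\tfrac12,\qquad L_x(\lambda)=\lambda+\ii K_x,\qquad U_x(\lambda)=\frac{L_x(\lambda)}{\lambda+\ii k}.
\]
We have $K_x^2=k^2$, so $U_x(\lambda)$ is unitary for real $\lambda$. For $I=\{l,\dots,r\}$ we set $L_I=L_r\cdots L_l$ and $U_I=U_r\cdots U_l$. We add the index $n$ when needed.

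The commutation relations of $\vec J$ give $[K_{x+1},K_x]=P_{x,x+1}(K_{x+1}-K_x)$. This is equivalent to Sutherland's identity \cite{Su}, $\ii[P_{x,x+1},L_{x+1}L_x]=L_x-L_{x+1}$. Summing over $x$ we obtain
\begin{equation}\label{suth}
\ii[H_I,L_I]=(\p_r-\p_l)L_I,
\end{equation}
where $\p_x$ differentiates the spectral parameter of the site $x$ only.

Next consider one site and two auxiliary spaces $V_n$, $V_{\tilde n}$, with operators $K$, $\tilde K$. The operator $p=K+\tilde K$ equals $j+1$, resp. $-j$, on the part of spin $j+\frac12$, resp. $j-\frac12$, of $\cc^2\otimes V_{2j}\subset\cc^2\otimes V_n\otimes V_{\tilde n}$. In particular it is invertible. From $K^2=k^2$ and $\tilde K^2=\tilde k^2$ one finds that $d=K-\tilde K-(k^2-\tilde k^2)p^{-1}$ satisfies
\begin{equation}\label{pd}
dp=-pd=[K,\tilde K],\qquad d^2p^2=\big((k+\tilde k)^2-p^2\big)\big(p^2-(k-\tilde k)^2\big).
\end{equation}
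With $w=\lambda-\tilde\lambda$ we then have
\begin{equation}\label{prod}
\begin{aligned}
(\lambda+\ii K)(\tilde\lambda+\ii\tilde K)={}&\lambda\tilde\lambda+\tfrac\ii2(\lambda+\tilde\lambda)p-\tfrac\ii2w(k^2-\tilde k^2)p^{-1}\\
&-\tfrac12(p^2-k^2-\tilde k^2)-\tfrac12d(\ii w+p).
\end{aligned}
\end{equation}
For the product in the opposite order, $\ii w+p$ is replaced by $\ii w-p$. This gives the Yang-Baxter relation of \cite{KRS}:
\begin{equation}\label{ybe}
R(w)L_{n,I}(\lambda)L_{\tilde n,I}(\tilde\lambda)=L_{\tilde n,I}(\tilde\lambda)L_{n,I}(\lambda)R(w).
\end{equation}
Here $R(w)$ acts on the spin $j$ part of $V_n\otimes V_{\tilde n}$ by a scalar $R_j$, with $R_j/R_{j-1}=(w+\ii j)/(w-\ii j)$. We normalize one $R_j$ to $1$. For real $w$ the matrix $R(w)$ is then unitary, with bounded derivative. If $n=\tilde n$, then $R(0)$ is, up to a sign, the exchange of the two factors.

\subsection{Charges and string densities}
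Following \cite{IMP} we set
\[
G_{n,I}=(2\pi\ii)^{-1}U_{n,I}^{-1}U_{n,I}',\qquad X_{n,I}=\tr G_{n,I}\in\fA_I .
\]
On one site, $G_n$ is $a_{n+1}$ times a projection, and $G_0=0$. Hence $0\leq X_{n,I}\leq|I|a_{n+1}$ on $\rr$. The function $X_{n,I}$ is rational and $O(|\lambda|^{-2})$, with poles only at $\pm\ii k$. Following \cite{IQDB} we define, for $n\geq1$ and $\mu\in\rr$, the selfadjoint operators
\[
\begin{aligned}
\hat h_{n,I}(\mu)&=|I|a_n(\mu)-X_{n,I}(\mu+\tfrac\ii2)-X_{n,I}(\mu-\tfrac\ii2),\\
\hat\sigma_{n,I}&=|I|a_n-X_{n+1,I}-X_{n-1,I},\qquad\hat\rho_{n,I}=\hat\sigma_{n,I}-\hat h_{n,I}.
\end{aligned}
\]
They are interpreted as the densities in rapidity of holes, of available states and of $n$-strings in $I$. Setting $\hat h_{0,I}=|I|\delta$, we obtain by Fourier transform
\begin{equation}\label{dual}
X_{n,I}=s*(|I|a_n-\hat h_{n,I}),\qquad\hat\sigma_{n,I}=s*(\hat h_{n-1,I}+\hat h_{n+1,I}).
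\end{equation}

\section{Hydrodynamic limits of states}\label{s3}
\subsection{Profiles}
\begin{definition}
Let $h=(h_n)_{n\geq1}$ be measurable functions of $(x,\mu)\in\rr^2$. Set $h_0=\delta(\mu)$ and
\[
\sigma_n=s*(h_{n-1}+h_{n+1}),\qquad\rho_n=\sigma_n-h_n .
\]
We call $h$ a \emph{profile} if $h_n\geq0$, $\rho_n\geq0$ and $\int h_n\,d\mu\leq1$ almost everywhere. A sequence $(\omega_T)_{T\in\mathbb N}$ of states on $\fA$ \emph{has the profile} $h$ if
\[
\lim_{T\to\infty}\omega_T\Big(\Big|T^{-1}\!\int g\,\hat h_{n,I_T}\,d\mu-\int_I\!\int g\,h_n\,d\mu\,dx\Big|^2\Big)=0
\]
for all $n\geq1$, all $g\in L^1(\rr)$ and all bounded intervals $I\subset\rr$.
\end{definition}
The same convergence then holds for $\hat\rho_n$ and $\hat\sigma_n$. Every profile satisfies $\sigma_n\leq1$. The profile $h_n=a_n$, $\rho_n=0$ is called the \emph{vacuum}.

\subsection{Assumptions}
Let $A_x$ be the translate by $x$ of a local observable $A$. A natural condition on the initial states is:
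\[
(L)\quad\begin{array}{l}
\text{for each local $A$ and each bounded interval $I$ there is $c\in\cc$}\\
\text{such that }\ \omega_T\big(|T^{-1}\sum_{x\in I_T}A_x-c|^2\big)\to0 .
\end{array}
\]
It holds for product states with one-site density matrices $\gamma(x/T)$, if $\gamma$ is piecewise continuous. It also holds for junctions of ergodic states, in particular of Gibbs states \cite{Ar} with arbitrary temperatures and magnetic fields. The next proposition is proved in Subsect.~\ref{s43}.
\begin{proposition}\label{init}
A sequence of states satisfying $(L)$ has a profile.
\end{proposition}

\subsection{Hydrodynamic limits}
Written with the decoupled kernel of \cite{Ta}, the equations of generalized hydrodynamics are
\begin{equation}\label{ghd}
\begin{aligned}
&\p_th_n+\p_x(v_nh_n)=0,\\
&v_n\sigma_n=s*(v_{n-1}h_{n-1}+v_{n+1}h_{n+1}),\qquad v_0h_0:=-\delta'(\mu).
\end{aligned}
\end{equation}
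They imply $\p_t\sigma_n+\p_x(v_n\sigma_n)=0$ and the more familiar form
\[
\p_t\rho_n+\p_x(v_n\rho_n)=0 .
\]
In the vacuum, $v_n=-a_n'/a_n$ is the group velocity of an $n$-string. By a \emph{solution} we mean a weak-$*$ continuous family of profiles $(h^t)_{t\in\rr}$ that satisfies \eqref{ghd} in the sense of distributions, for some $v_n$ with $\sup_n\|v_n\|_\infty<\infty$.

\begin{theorem}\label{main}
Let $(\omega_T)$ be a sequence of states with profile $h^0$, for instance one satisfying $(L)$. Then \eqref{ghd} has a unique solution $(h^t)$ with initial value $h^0$, and one can take $|v_n|\leq\pi$. For every $t\in\rr$, the sequence $(\omega_T\circ\tau_{Tt})$ has the profile $h^t$.
\end{theorem}
We deduce it from Thm.~\ref{adia} in Subsect.~\ref{s47}.

\section{An adiabatic theorem for string modes}\label{s4}
\subsection{Additivity of the charges}
\begin{lemma}\label{add}
Uniformly for real $\lambda,\tilde\lambda$ and adjacent intervals $I,J$ we have:
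\begin{enumerate}
\item $G_{n,I}(\lambda)=X_{n,I}(\lambda)\otimes\one+O(1)$;
\item $[U_{n,I}(\lambda),X_{\tilde n,I}(\tilde\lambda)]=O(1)$;
\item $X_{n,I\cup J}(\lambda)=X_{n,I}(\lambda)+X_{n,J}(\lambda)+O(1)$.
\end{enumerate}
Moreover $X_{n,I}(\lambda)$, applied to the vector with all spins up, is $O(1)$.
\end{lemma}
\begin{proof}
Write \eqref{ybe} as $\tilde UU=RU\tilde UR^{-1}$ and take the logarithmic derivative in $\tilde\lambda$. All factors are unitary and $R'$ is bounded, so
\begin{equation}\label{conj}
U^{-1}\tilde GU=R\tilde GR^{-1}+O(1).
\end{equation}
Take first $n=\tilde n$ and $\lambda=\tilde\lambda$. Then $R\tilde GR^{-1}$ and $U$ act trivially on the second copy of $V_n$. Hence $[\tilde G,C]=O(1)$ for every unitary $C$ on that copy, and averaging over $C$ gives (1).

Inserting (1) into \eqref{conj} gives (2). If $I$ lies to the left of $J$, then $G_{I\cup J}=G_I+U_I^{-1}G_JU_I$. Since $X_J$ commutes with $U_I$, (3) follows from (1).

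Finally, $U_I(\lambda)$ fixes the product of all highest weight vectors for every $\lambda$. So $G_I$ annihilates this vector, and we apply (1).
\end{proof}

\subsection{Energy norms}
We fix $n\geq1$ and mostly drop it from the notation. We equip $\End V_n$ with the scalar product $\tr(C^*\tilde C)$, and write $\dagger$ for the corresponding adjoint. Under conjugation by $SU(2)$, $\End V_n$ splits into the spins $j=0,\dots,n$. The spin $0$ part is $\cc\one$. The others form the space $W$ of traceless matrices.

For $\mu\in\rr$ and $0\leq\epsilon<\frac12$ consider the map
\[
\End V_n\ni C\longmapsto L_I(\mu-\tfrac\ii2+\ii\epsilon)^{-1}\,C\,L_I(\mu-\tfrac\ii2-\ii\epsilon)\in\fA_I\otimes\End V_n .
\]
It is a matrix with entries in $\fA_I$, hence an operator $E_{\epsilon,I}(\mu)$ on $\cH_I\otimes\End V_n$. We have $E_{\epsilon,I}=E_{\epsilon,l}\cdots E_{\epsilon,r}$.

This operator is not unitary. We introduce the \emph{energy} $\tr(C^*e_\epsilon C)$, where $e_\epsilon$ acts on the spin $j$ part by the scalar $e_\epsilon(j)$ defined by
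\[
e_\epsilon(1)=2,\qquad\frac{e_\epsilon(j-1)}{e_\epsilon(j)}=\frac{j-1+2\epsilon}{j+1-2\epsilon}.
\]
The energy is positive definite for $\epsilon>0$. Note that $e_\epsilon(0)=2\epsilon/(1-\epsilon)$ and $e_0(j)=j(j+1)$. Thus at $\epsilon=0$ it becomes the Dirichlet form $\sum_\alpha\tr|[J^\alpha,C]|^2$, whose kernel is $\cc\one$.

\begin{lemma}\label{energy}
One has $E_{\epsilon,I}^\dagger e_\epsilon E_{\epsilon,I}=e_\epsilon$.
\end{lemma}
\begin{proof}
It suffices to treat one site. Left multiplication by $\vec J$ and right multiplication by $-\vec J$ identify $\End V_n$ with $V_n\otimes V_n$. With $\lambda=\mu-\frac\ii2+\ii\epsilon$ this gives
\begin{equation}\label{onesite}
E_\epsilon=(\lambda^2+k^2)^{-1}(\lambda-\ii K)(\bar\lambda-\ii\tilde K).
\end{equation}
Let $\epsilon>0$. We apply \eqref{ybe} with parameters $-\lambda,-\bar\lambda$, so that $w=\ii(1-2\epsilon)$. The exchange of the two factors acts as $\pm(-1)^j$, so its product with $R(w)$ is a multiple of $e_\epsilon$. Hence
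\[
e_\epsilon(\lambda-\ii K)(\bar\lambda-\ii\tilde K)=(\bar\lambda-\ii K)(\lambda-\ii\tilde K)e_\epsilon .
\]
Multiplying on the left by $(\lambda+\ii\tilde K)(\bar\lambda+\ii K)$ proves the claim. The case $\epsilon=0$ follows by continuity.
\end{proof}

From now on $W$ carries the energy norm given by $e_0$, and $*$ on operators denotes the corresponding adjoint. Since $E_0$ fixes $\one$, it has the block form
\[
E_{0,I}=\begin{pmatrix}1&\tilde Z_I\\0&M_I\end{pmatrix}\quad\text{on }\cH_I\otimes(\cc\one\oplus W).
\]
By Lemma~\ref{energy}, $M_I(\mu)=M_l\cdots M_r$ is unitary. The next lemma is an explicit form of a known fusion rule \cite{KRS,CP}.

\begin{lemma}\label{fusion}
There is an $SU(2)$-equivariant linear isomorphism $W\to V_{n+1}\otimes V_{n-1}$, independent of $\mu$ and $I$, under which
\[
M_I=z^{|I|}\,U_{n+1,I}^{-1}U_{n-1,I}^{-1},\qquad z(\mu)=\frac{\mu-\ii n/2}{\mu+\ii n/2}.
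\]
Consequently, both $M_I'M_I^{-1}$ and $M_I^{-1}M_I'$ equal $2\pi\ii\,\hat\sigma_I\otimes\one+O(1)$.
\end{lemma}
\begin{proof}
Consider one site, and let $\lambda=\mu-\frac\ii2$. We must compare $(\lambda^2+k^2)M$, given by \eqref{onesite}, with the operator $(\mu-\ii K)(\mu-\ii\tilde K)$ built from $V_{n+1}\otimes V_{n-1}$. By \eqref{prod} both have the form
\[
\mu^2-\ii\mu p+k^2+\tfrac14-\tfrac12p^2+\mathcal O,
\]
with $\mathcal O=-\frac12d(p-1)$ in the first case and $\mathcal O=-\frac12dp$ in the second. In both cases $\mathcal O$ is $SU(2)$-invariant, does not depend on $\mu$ and anticommutes with $p$. By \eqref{pd} it satisfies
\[
\mathcal O^2=\tfrac14(p^2-4k^2)(p^2-1).
\]

Both auxiliary spaces are isomorphic to $\bigoplus_{j=1}^nV_{2j}$. The eigenvalues of $p$ are $2,\dots,n+1$ and $-1,\dots,-n$, and its eigenspaces are irreducible. So $\mathcal O$ vanishes for $p=-1$ and $p=n+1$. For $2\leq j\leq n$ it exchanges, invertibly, the eigenspace $\{p=j\}\subset\cc^2\otimes V_{2j-2}$ and the eigenspace $\{p=-j\}\subset\cc^2\otimes V_{2j}$.

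By Schur's lemma, we can rescale the isomorphism on $V_4,V_6,\dots$ in turn so that the two operators $\mathcal O$ agree on $\{p=j\}$. They then agree on $\{p=-j\}$, because their squares are equal. Since $\lambda^2+k^2=(\mu+\ii\frac n2)(\mu-\ii\frac{n+2}2)$, the formula for $M$ follows. The last statement follows from $z'/z=2\pi\ii a_n$ and Lemma~\ref{add} (1), (2).
\end{proof}

We now define the modes. Let
\[
B_I(\mu)=\ii(L_I^{-1}L_I')(\mu-\tfrac\ii2)\in\fA_I\otimes\End V_n,\qquad b_I=\tr B_I .
\]
The definitions give $b_I+b_I^*=2\pi\hat h_I$. Let $Z_I(\mu)\in\fA_I\otimes W$ be the traceless part of $B_I$, viewed as an operator $\cH_I\to\cH_I\otimes W$. If $I$ lies to the left of an adjacent interval $J$, then
\begin{equation}\label{cocycle}
Z_{I\cup J}=Z_I+M_IZ_J,\qquad\text{hence}\qquad Z_I=\sum_{x\in I}M_{<x}Z_x .
\end{equation}
Here $Z_x=Z_{\{x\}}$, and subscripts like $<x$ denote the corresponding part of the interval.

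\begin{proposition}\label{car}
Uniformly for $\mu\in\rr$ we have $Z_I=O(|I|^{1/2})$ and
\[
Z_I^*Z_I=2\pi\hat h_I,\qquad Z_IZ_I^*=2\pi\hat\rho_I\otimes\one+O(|I|^{1/2}).
\]
\end{proposition}
\begin{proof}
We fix $I$ and expand Lemma~\ref{energy} at $\epsilon=0$. Letting $B$ act by left multiplication, we have
\[
\p_\epsilon E_\epsilon|_{\epsilon=0}=NE_0,\qquad N=-2B-\ii E_0'E_0^{-1}.
\]
In particular $E_\epsilon\one=(1-2\epsilon b)\one-2\epsilon Z+O(\epsilon^2)$. The $(\cc\one,\cc\one)$ entry of the identity reads
\[
e_\epsilon(0)\big(1-2\epsilon(b+b^*)\big)+4\epsilon^2Z^*Z=e_\epsilon(0)+O(\epsilon^3).
\]
Hence $Z^*Z=b+b^*=2\pi\hat h$.

Write $\dot e=\p_\epsilon e_\epsilon|_{\epsilon=0}=2\oplus e_0D$, where $D$ is a fixed matrix on $W$. At first order the identity gives
\[
N^\dagger e_0+e_0N+\dot e=(E_0^{-1})^\dagger\dot e\,E_0^{-1},\qquad
E_0^{-1}=\begin{pmatrix}1&-\tilde ZM^{-1}\\0&M^{-1}\end{pmatrix}.
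\]
The $(\cc\one,W)$ entry yields $\tilde ZM^{-1}=Z^\dagger e_0=Z^*$. The $(W,W)$ entry, multiplied on the left by $e_0^{-1}$, then yields
\[
N_W^*+N_W+D=2ZZ^*+MDM^{-1},\qquad N_W=-2B_W-\ii M'M^{-1},
\]
where $B_W$ is the $(W,W)$ entry of $B$. Now $B_W=b\otimes\one+O(\|Z\|)$ and $M$ is unitary. By Lemma~\ref{fusion},
\[
ZZ^*=2\pi(\hat\sigma-\hat h)\otimes\one+O(1+\|Z\|).
\]
Since $\hat h\geq0$ and $\hat\sigma=O(|I|)$, this gives $\|Z\|^2\leq C(|I|+\|Z\|)$. The proposition follows.
\end{proof}

\subsection{Macroscopic observables}\label{s43}
By Prop.~\ref{car} and \eqref{dual}, the operators $\hat h_I$, $\hat\rho_I$ and $\hat\sigma_I'$ are $O(|I|)$, uniformly in $\mu$.

\begin{lemma}\label{weak}
Let $\Lambda\subset\rr$ be a bounded interval and $g\in L^1(\rr)$. Then, uniformly for adjacent $I,J\subset\Lambda_T$,
\[
\int g\,(\hat\rho_{I\cup J}-\hat\rho_I-\hat\rho_J)\,d\mu=o(T),
\]
and likewise for $\hat h$. The estimate also holds uniformly for operator-valued functions $g$ with a common compact support, bound and Lipschitz constant.
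\end{lemma}
\begin{proof}
If $g$ is a translate of $s$, the integral is $O(1)$ by \eqref{dual} and Lemma~\ref{add} (3). These translates span a dense subspace of $L^1$ by Wiener's theorem, and the bracket is $O(T)$ pointwise. This proves the first claim. For the second, we replace $g$ by a step function on a fine fixed grid.
\end{proof}

Let $\mathfrak B$ be the $C^*$-algebra of bounded sequences $(A_T)$ in $\fA$, modulo those that tend to $0$ in norm. Let $\fC\subset\mathfrak B$ be the unital $C^*$-subalgebra generated by the sequences $T^{-1}\int g\,\hat h_{n,I_T}d\mu$. By the density used above, it is also generated by the sequences $T^{-1}X_{n,I_T}(\lambda)$ with $\lambda\in\rr$.

We apply Lemma~\ref{add} (3) to the $\ell$ tilings of $\zz$ by intervals of length $\ell$, and average. This gives
\begin{equation}\label{aver}
\limsup_{T\to\infty}\Big\|T^{-1}X_{n,I_T}(\lambda)-T^{-1}\sum_{x\in I_T}\ell^{-1}X_{n,[x,x+\ell[}(\lambda)\Big\|\leq C|I|\ell^{-1}.
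\end{equation}
Averages of local observables commute in $\mathfrak B$. Hence $\fC$ is commutative.

The value of a character of $\fC$ on the generator $T^{-1}\int g\,\hat h_{n,I_T}d\mu$ is linear in $g$, additive in $I$ and bounded by $C|I|\|g\|_1$. So it equals $\int_I\int gh_n$ for some $h_n\in L^\infty(\rr^2)$. Prop.~\ref{car} gives $h_n\geq0$. The inequality $X_n\geq0$ gives $s*h_n\leq s*a_n$, and hence $\int h_nd\mu\leq1$. Finally \eqref{dual} and Prop.~\ref{car} give $\rho_n\geq0$. Thus \emph{every character of $\fC$ is a profile}, and we regard the elements of $\fC$ as functions of the profile.

A sequence of states and a free ultrafilter on $\mathbb N$ define a state on $\fC$. This is a probability measure on profiles, which we call a \emph{limit law}. The sequence has the profile $h$ if and only if every limit law is the Dirac mass at $h$.

\begin{proof}[Proof of Prop.~\ref{init}]
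By $(L)$ and \eqref{aver}, each generator has zero variance under any limit law, and its mean does not depend on the ultrafilter.
\end{proof}

\subsection{Mode decomposition}
We now identify the two-point function of the modes at rapidities a distance of order $T^{-1}$ apart.

\begin{proposition}\label{static}
Let $f\in C_c^\infty(\rr)$, $\kappa\in\rr$ and $\Lambda=[x_-,x_+]$. Set $\tilde\mu=\mu+\kappa/T$. The sequence
\[
T^{-1}\int f(\mu)\,Z_{\Lambda_T}(\tilde\mu)Z_{\Lambda_T}(\mu)^*\,d\mu
\]
equals $\cN[f]\otimes\one$ in $\mathfrak B\otimes\End W$, where $\cN[f]\in\fC$ is the function
\[
\cN[f]=2\pi\int f(\mu)\int_\Lambda\exp\Big(2\pi\ii\kappa\int_{x_-}^x\sigma_n(\tilde x,\mu)\,d\tilde x\Big)\rho_n(x,\mu)\,dx\,d\mu .
\]
\end{proposition}
\begin{proof}
For $x\in\Lambda_T$ and $C\in\fA_{\geq x}\otimes\End W$ we set
\[
\Phi_x(\mu)C=M_{<x}(\tilde\mu)\,C\,M_{<x}(\mu)^{-1},\qquad\Theta_x=\Phi_x\one .
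\]
The operator $\hat\sigma_{<x}$ commutes with $C$, and it varies by $O(1)$ between $\mu$ and $\tilde\mu$. Lemma~\ref{fusion} therefore gives
\begin{equation}\label{phi}
\Phi_x'(\mu)C=O(\|C\|),\qquad\Theta_x=\exp\big(2\pi\ii\kappa T^{-1}\hat\sigma_{<x}(\mu)\big)\otimes\one+O(T^{-1}).
\end{equation}
For the second estimate one differentiates $\Theta_x$ in $\kappa$. Moreover
\[
T(\Theta_{x+1}-\Theta_x)=\Phi_x\big[T(M_x(\tilde\mu)M_x(\mu)^{-1}-1)\big]
\]
is bounded and Lipschitz in $\mu$, uniformly in $x$ and $T$.

By \eqref{cocycle},
\[
Z(\tilde\mu)Z(\mu)^*=\sum_x\Phi_x(\mu)\big[Z_x(\tilde\mu)Z_{\geq x}(\mu)^*+M_x(\tilde\mu)Z_{>x}(\tilde\mu)Z_x(\mu)^*\big].
\]
We integrate this against $f$. In the first term we replace $Z_x(\tilde\mu)$ by $Z_x(\mu)$. In the second we take $\tilde\mu$ as integration variable, and then shift the arguments of $f$, $\Phi_x$ and $Z_x^*$ by $\kappa/T$. By \eqref{phi} and Prop.~\ref{car}, each of these changes costs $O(T^{-1/2})$ per site. The bracket becomes
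\[
Z_{\geq x}Z_{\geq x}^*-M_xZ_{>x}Z_{>x}^*M_x^*,
\]
evaluated at $\mu$. Hence
\[
\int f\,Z(\tilde\mu)Z(\mu)^*d\mu=\int f\sum_x\Theta_x(Q_x-Q_{x+1})\,d\mu+O(T^{1/2}),
\]
where $Q_x=M_{<x}Z_{\geq x}Z_{\geq x}^*M_{<x}^{-1}$. Since $\hat\rho_{\geq x}$ commutes with $M_{<x}$, Prop.~\ref{car} gives $Q_x=2\pi\hat\rho_{\geq x}+O(T^{1/2})$. We have $\sum_x\|\Theta_{x+1}-\Theta_x\|=O(1)$. Summing by parts, we may thus replace $Q_x$ by $2\pi\hat\rho_{\geq x}$, with a total error $O(T^{1/2})$.

Now cut $\Lambda$ into intervals $J$ of equal length $\delta$, and write $J_T=[x_1,x_2[$. The contribution of $J_T$ to the sum is $2\pi$ times
\[
\Theta_{x_1}(\hat\rho_{\geq x_1}-\hat\rho_{\geq x_2})+\sum_{x_1<x<x_2}(\Theta_x-\Theta_{x-1})(\hat\rho_{\geq x}-\hat\rho_{\geq x_2}).
\]
After integration against $f$, Lemma~\ref{weak} allows us to replace $\hat\rho_{\geq x}-\hat\rho_{\geq x_2}$ by $\hat\rho_{[x,x_2[}=O(\delta T)$. The second term then contributes $O(\delta^2T)+o(T)$. By \eqref{phi}, the first term divided by $T$ defines an element of $\fC$, namely
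\[
\int f\exp\Big(2\pi\ii\kappa\int_{x_-}^{\inf J}\sigma_n\Big)\int_J\rho_n\,dx\,d\mu .
\]
Here we have again approximated a Lipschitz function of $\mu$ by step functions. The sum over $J$ is a Riemann sum. It converges as $\delta\to0$, uniformly in the profile, because $0\leq\rho_n\leq\sigma_n\leq1$.
\end{proof}

\subsection{Evolution of the modes}
Let $w_0$ be the unit vector of highest weight $n$ in $W$. We define $\zeta_I(\mu)\in\fA_I$ by
\[
\zeta_I(\mu)\psi=Z_I(\mu)^*(\psi\otimes w_0).
\]
It annihilates $n$ magnons.

\begin{lemma}\label{evol}
Let $I=\{l,\dots,r\}$ with $|I|>T$. Let $\Pi$ project onto the vectors whose spins are up at $l$ and at the last $T$ sites of $I$. Then, locally uniformly in $\mu$ and for some $c>0$,
\[
\big([H_I,\zeta_I(\mu)]-2\pi a_n(\mu)\zeta_I(\mu)\big)\Pi=O(\ee^{-cT}).
\]
\end{lemma}
\begin{proof}
Both sides of \eqref{suth} are derivations that commute with $\p_\lambda$. So the same identity holds for $B_I$, and hence for $Z_I$. By \eqref{cocycle} its adjoint reads
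\[
\ii[H_I,Z_I^*]=(Z_r')^*M_{<r}^*-(Z_l')^*-Z_{>l}^*(M_l')^* .
\]
On one site, $Z_x^*$ and $(Z_x')^*$ annihilate $\uparrow\otimes\,w_0$, since they preserve the weight. By Lemma~\ref{fusion}, $M_x^*$ multiplies this vector by $\bar z$. So on vectors $\Pi\psi\otimes w_0$, the last two terms give
\[
-\overline{(z'/z)}\,\zeta_I\Pi\psi=2\pi\ii a_n\zeta_I\Pi\psi .
\]

It remains to show that the component of $M_{<r}^*(\Pi\psi\otimes w_0)$ in $\cH_I\otimes w_0^\perp$ is exponentially small. The last $T-1$ factors of $M_{<r}^*=M_{r-1}^*\cdots M_l^*$ act on up spins. Each of them acts on $W$ either by $m_0=\langle\uparrow|M^*|\uparrow\rangle$, which preserves the weight, or by $m_1=\langle\downarrow|M^*|\uparrow\rangle$, which raises it by one. So $m_1$ occurs at most $2n$ times.

By Lemma~\ref{fusion}, $m_0$ is triangular in the product weight basis of $V_{n+1}\otimes V_{n-1}$. Up to a phase, its diagonal entries are
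\[
\prod_{\pm}\frac{\mu+\ii(j_\pm+\frac12)}{\mu+\ii(k\pm\frac12)},\qquad|j_\pm|\leq\tfrac{n\pm1}2 .
\]
These have modulus less than $1$, except at the highest weight. Thus $m_0$ has spectral radius less than $1$ on $w_0^\perp$. The component in question is therefore a sum of $O(T^{2n})$ exponentially small terms.
\end{proof}

\subsection{Adiabatic theorem}
We call a profile \emph{compact} if it equals the vacuum for large $|x|$. For such a profile and $t\in\rr$ we set
\begin{equation}\label{heights}
y_n(x,\mu)=a_nx+a_n't+\int_{-\infty}^x(\sigma_n-a_n),\qquad\eta_n=y_n-\int_{-\infty}^x\rho_n .
\end{equation}
Let $\nu_n^t[h](\mu)$ be the image of the measure $\rho_n(x,\mu)dx$ under $x\mapsto y_n(x,\mu)$. Its density is the occupation number $\rho_n/\sigma_n$, as a function of $y_n$. Since $0\leq\rho_n\leq\p_xy_n$, we obtain
\begin{equation}\label{fix}
\eta_n=F_n(y_n,\mu),\qquad y_n=s*(\eta_{n-1}+\eta_{n+1}),\qquad\eta_0:=x\delta+t\delta',
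\end{equation}
where $F_n(y,\mu)=y-\nu_n^t[h](\mu)(]-\infty,y])$ is nondecreasing and $1$-Lipschitz in $y$.

\begin{lemma}\label{comp}
Let the functions $F_n(\cdot,\mu)$ be nondecreasing and $1$-Lipschitz. Let $(\eta_n)_{n\geq1}$ and $(\tilde\eta_n)_{n\geq1}$ be bounded sequences in $L^1(d\mu)$ which solve \eqref{fix} at the points $(t,x)$ and $(\tilde t,\tilde x)$. If $\tilde x-x\geq\pi|\tilde t-t|$, then $\eta_n\leq\tilde\eta_n$ and $y_n\leq\tilde y_n$ for all $n\geq1$. In particular, bounded solutions of \eqref{fix} are unique.
\end{lemma}
\begin{proof}
Since $|s'|\leq\pi s$, we have $s*\eta_0\leq s*\tilde\eta_0$. Let $d_0=0$ and $d_n=\|(\eta_n-\tilde\eta_n)_+\|_{L^1}$. Then
\[
d_n\leq\|(y_n-\tilde y_n)_+\|_{L^1}\leq\tfrac12(d_{n-1}+d_{n+1}).
\]
A bounded, nonnegative, convex sequence with $d_0=0$ vanishes.
\end{proof}

\begin{theorem}\label{adia}
Assume that $(\omega_T)$ has the profile $h^0$, and that in $\omega_T$ all spins outside $[-RT,RT]$ are up. Then for each $t\in\rr$ the sequence $(\omega_T\circ\tau_{Tt})$ has a profile $h^t$. It is the only compact profile such that
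\begin{equation}\label{inv}
\nu_n^t[h^t](\mu)=\nu_n^0[h^0](\mu)\quad\text{for all $n\geq1$ and almost all }\mu .
\end{equation}
\end{theorem}
\begin{proof}
Let $R_1=R+c_0|t|+1$, $R_2=R_1+c_0|t|+1$ and $\Lambda=[-R_2-2,R_2+2]$. By \eqref{lr}, the spins outside $[-R_1T,R_1T]$ are up at time $Tt$, with an exponentially small error. The last claim of Lemma~\ref{add} then shows that any limit law $\mathbb P$ at time $Tt$ is carried by profiles equal to the vacuum for $|x|>R_1$. Again by \eqref{lr}, $\mathbb P$ does not change if we replace $\tau$ by the evolution generated by $H=H_{\Lambda_T}$.

We purify the restriction of $\omega_T$ to $\Lambda_T$ by a vector $\psi$, and we write $\psi(u)=\ee^{-\ii uH}\psi$. Let $A=(A_T)$ be a polynomial in generators of $\fC$ whose intervals lie in $[-R_1,R_1]$. Set
\[
\phi(u)=\ee^{-\ii(u-Tt)H}A_T\psi(Tt).
\]
For $u$ between $0$ and $Tt$, both $\psi(u)$ and $\phi(u)$ have all spins up outside $[-R_2T,R_2T]$, with an exponentially small error. By Lemma~\ref{evol} and Duhamel's formula,
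\[
\zeta(\mu)\psi(Tt)=\ee^{2\pi\ii a_n(\mu)Tt}\,\ee^{-\ii TtH}\zeta(\mu)\psi(0)+O(\ee^{-cT}),
\]
and the same holds for $\phi$.

By Prop.~\ref{static}, $\cN[f]$ is represented by $\cN_T[f]=T^{-1}\int f\,\zeta(\tilde\mu)^*\zeta(\mu)\,d\mu$. We have $\zeta=O(T^{1/2})$ and $T(a_n(\tilde\mu)-a_n(\mu))\to\kappa a_n'(\mu)$. Setting $f_t=f\ee^{2\pi\ii\kappa ta_n'}$, we obtain
\[
\big(\phi(Tt)\,\big|\,\cN_T[f_t]\psi(Tt)\big)=\big(\phi(0)\,\big|\,\cN_T[f]\psi(0)\big)+o(1).
\]
Let $N_0$ be the value of $\cN[f]$ at $h^0$. By hypothesis $\|(\cN_T[f]-N_0)\psi(0)\|\to0$. So the right hand side equals $N_0(\phi(Tt)|\psi(Tt))+o(1)$. This means that
\[
\int\bar A\,(\cN[f_t]-N_0)\,d\mathbb P=0 .
\]
The functions $A$ are dense in $L^2(\mathbb P)$ by the Stone-Weierstrass theorem. Hence $\cN[f_t]=N_0$ on the support of $\mathbb P$.

We now replace $f$ by $f\ee^{2\pi\ii\kappa a_nx_-}$, where $x_-=\inf\Lambda$. We find that
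\[
\int f(\mu)\int\ee^{2\pi\ii\kappa y}\,\nu_n^t[h](\mu)(dy)\,d\mu=\int f(\mu)\int\ee^{2\pi\ii\kappa y}\,\nu_n^0[h^0](\mu)(dy)\,d\mu
\]
for all $n,f,\kappa$ and all $h$ in the support of $\mathbb P$. So every such $h$ satisfies \eqref{inv}.

For any compact profile, the functions $\eta_n(x,\cdot)$ are bounded in $L^1$ uniformly in $n$, since $\int h_nd\mu\leq1$ and $\|a_n'\|_{L^1}\leq2$. By \eqref{fix} and Lemma~\ref{comp}, condition \eqref{inv} determines $\eta_n$, and hence $h_n=\p_x\eta_n$. Therefore all limit laws are the same Dirac mass.
\end{proof}

\subsection{Proof of Thm.~\ref{main}}\label{s47}
\hfill

\emph{The equations, for the states of Thm.~\ref{adia}.} Let $\eta_n(t,x,\mu)$ and $y_n(t,x,\mu)$ be given by \eqref{heights} for the profile $h^t$. They satisfy \eqref{fix} with $F_n$ independent of $t$. By Lemma~\ref{comp} they are nondecreasing along the cone $dx\geq\pi|dt|$. Moreover $0\leq\p_x\eta_n\leq\p_xy_n\leq1$. So for almost all $\mu$ they are Lipschitz in $(t,x)$, and $|\p_ty_n|\leq\pi\sigma_n$.

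We can therefore write $\p_ty_n=-v_n\sigma_n$ with $|v_n|\leq\pi$. The chain rule for Lipschitz functions gives $\p_t\eta_n=-v_nh_n$. Differentiating this in $x$ gives the first equation in \eqref{ghd}. Differentiating $y_n=s*(\eta_{n-1}+\eta_{n+1})$ in $t$ gives the second.

\emph{Uniqueness.} Consider any solution, with $|v_n|\leq V$. For almost all $\mu$ we define Lipschitz functions of $(t,x)$ by
\begin{equation}\label{pot}
d\eta_n=h_n(dx-v_ndt),\qquad\eta_n(0,0,\mu)=0,\qquad y_n=s*(\eta_{n-1}+\eta_{n+1}),
\end{equation}
with $\eta_0$ as before. Then $dy_n=\sigma_n(dx-v_ndt)$ and $\|\eta_n(t,x,\cdot)\|_{L^1}\leq|x|+V|t|$.

Since $0\leq h_n\leq\sigma_n$, there are nondecreasing $1$-Lipschitz functions $F_n(\cdot,\mu)$ such that $\chi=\eta_n-F_n(y_n,\mu)$ vanishes for $t=0$, $|x|\leq R$. They can be chosen to depend only on the restriction of $h^0$ to $|x|\leq R$.

The function $\chi$ is Lipschitz and $(\p_t+v_n\p_x)\chi=0$. Hence
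\[
\p_t(\chi^2\sigma_n)+\p_x(v_n\chi^2\sigma_n)=0 .
\]
As $|v_n|\leq V$, it follows that $\chi^2\sigma_n=0$ in the region $|x|+V|t|\leq R$. Since $|d\chi|\leq C\sigma_n$, we get $d(\chi^2)=0$ there, and so $\chi=0$. Thus \eqref{fix} holds in this region. By Lemma~\ref{comp}, the values of $\eta_n$ in this region are determined by the restriction of $h^0$ to $|x|\leq R$.

\emph{General states.} Let $\omega_T^R$ be the restriction of $\omega_T$ to $[-RT,RT]$, extended by up spins. Its profile is $h^0$ for $|x|\leq R$ and the vacuum elsewhere. The first step gives a solution with this initial value. By the second step, the solutions for $R$ and $\tilde R>R$ agree on $|x|+\pi|t|\leq R$, and so do their currents $v_nh_n$. They therefore define a solution $(h^t)$ with initial value $h^0$.

By \eqref{lr}, the difference of $\omega_T\circ\tau_{Tt}$ and $\omega_T^R\circ\tau_{Tt}$ tends to zero on $\fA_{I_T}$ whenever $I\subset\{|x|\leq R-c_0|t|-1\}$. Since $R$ is arbitrary, Thm.~\ref{adia} shows that $(\omega_T\circ\tau_{Tt})$ has the profile $h^t$. \qed

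\section{Further results on energy transport and junctions}\label{s5}
\subsection{The energy density}
\begin{proposition}
In the setting of Thm.~\ref{main}, let $I$ be a bounded interval. In the states $\omega_T\circ\tau_{Tt}$ we have, in mean square,
\[
T^{-1}\sum_{x\in I_T}(1-P_{x,x+1})\longrightarrow\sum_{n\geq1}\int_I\!\int2\pi a_n(\mu)\,\rho_n^t(x,\mu)\,d\mu\,dx .
\]
\end{proposition}
\begin{proof}
For $n=1$, the operator $U_x(0)$ exchanges the site $x$ with the auxiliary spin. This gives
\[
2\pi X_{1,I_T}(0)=\tfrac12+\sum_{x,x+1\in I_T}(1-P_{x,x+1}).
\]
By \eqref{dual}, the limit is $2\pi\int_I(s*(a_1-h_1^t))(x,0)\,dx$. On the other hand, summation by parts gives
\[
\sum_{n=1}^Na_n*\rho_n=s*(a_1-h_1)+s*(a_N*h_{N+1}-a_{N+1}*h_N).
\]
The last term is $O(N^{-1})$, uniformly in $x$ and $\mu$.
\end{proof}

\subsection{Junction of two homogeneous states}
Let $\omega^-$ and $\omega^+$ be ergodic translation invariant states, for instance Gibbs states at different temperatures. By Prop.~\ref{init} they have profiles, which do not depend on $x$. Let $\vartheta_n^\pm(\mu)=\rho_n^\pm/\sigma_n^\pm$ be their occupation numbers, with the convention $0/0=0$. Let $\omega$ be the product of $\omega^-$ on $\{x<0\}$ and $\omega^+$ on $\{x\geq0\}$. The following formula was predicted in \cite{CDY,BCDF}.

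\begin{theorem}
The profile of $(\omega\circ\tau_{Tt})$ depends only on $x/t$ and $\mu$ for $t>0$. Almost everywhere it satisfies
\[
\rho_n=\vartheta_n^-\sigma_n\quad\text{if }x/t<v_n,\qquad\rho_n=\vartheta_n^+\sigma_n\quad\text{if }x/t>v_n .
\]
\end{theorem}
\begin{proof}
The initial profile is invariant under dilations. By uniqueness, the functions $\eta_n$ and $y_n$ in \eqref{pot} are homogeneous of degree one in $(t,x)$. Euler's identity then gives $y_n=\sigma_n(x-tv_n)$.

As shown in Subsect.~\ref{s47}, we have $\eta_n=F_n(y_n,\mu)$. Here we can take $F_n(y,\mu)=(1-\vartheta_n^\pm(\mu))y$ for $\pm y\geq0$. Differentiating in $x$ gives the claim.
\end{proof}

\begin{remark}
The occupation numbers at infinite temperature can be read off from Prop.~\ref{car}. The operators $Z^*Z$ and $ZZ^*$ have the same trace, and $\dim W=n(n+2)$. Hence $h_n=n(n+2)\rho_n$ in the tracial state. This is the value $\vartheta_n=(n+1)^{-2}$ obtained in \cite{Ta} from the string hypothesis.
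\end{remark}

\end{document}
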